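\documentclass[a4paper, 11pt]{article}
\title{On Greenberg's Generalized Conjecture for a fixed CM-field and most primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{stmaryrd}
\usepackage{enumitem}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\pe}{\mathfrak{p}}
\newcommand{\Pe}{\mathfrak{P}}
\newcommand{\qu}{\mathfrak{q}}
\newcommand{\Qu}{\mathfrak{Q}}
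\newcommand{\er}{\mathfrak{r}}
\newcommand{\Er}{\mathfrak{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\an}{\mathrm{a}}
\newcommand{\bbr}[1]{\llbracket #1 \rrbracket}
\newcommand{\wtk}{\widetilde{k}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}

\begin{document}
\maketitle

\begin{abstract}
We prove Greenberg's Generalized Conjecture, without any unproved hypothesis, for fixed number fields and sets of primes of density close to $1$. If a CM-field contains the $N$-th roots of unity, then the conjecture holds at all of its ordinary primes outside a set of upper density $O(\log N/\varphi(N))$. It follows that almost every cyclotomic field satisfies the conjecture for a proportion $1-o(1)$ of the primes, and that there is an absolute $N$ such that every CM-field containing the $N$-th roots of unity satisfies it for more than $99\%$ of the primes. The proof has two parts. First, for a CM-field of degree at least $8$ and an odd ordinary prime $p$ not dividing the class number, we show that the conjecture holds as soon as one real unit is not a $p$-th power, up to roots of unity, in one $p$-adic completion. Second, we bound the density of the primes at which all cyclotomic units of level $N$ are local $p$-th powers.
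\end{abstract}

\section{Introduction}
Fix a prime number $p$. Given an algebraic extension $K$ of $\Q$, write $L(K)$ for its largest unramified abelian pro-$p$-extension and set $X(K)\coloneqq\Gal(L(K)/K)$. For a number field $k$, the composite of its $\Z_p$-extensions is written $\wtk$. The group $X(\wtk)$ is a finitely generated module over $\Z_p\bbr{\Gal(\wtk/k)}$, the unramified Iwasawa module of $\wtk/k$. We write $h(k)$ for the class number, $E(k)$ for the unit group, and $S_p(k)$ for the set of primes above $p$.

When $k$ is a CM-field, $k^+$ is its maximal real subfield and a bar denotes complex conjugation. We call $p$ \emph{ordinary} for $k$ if every prime in $S_p(k^+)$ splits in $k$, that is, if $k$ has a $p$-adic CM-type. Densities of sets of primes are natural densities relative to the set of all primes.

In this article the field stays fixed and the prime varies.

\subsection{Greenberg's Generalized Conjecture}
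Our subject is the following conjecture.
\begin{conjecture}[Greenberg's Generalized Conjecture (GGC) {\cite[Conjecture~(3.5)]{Greenberg2001}}]
For every number field $k$ and every prime $p$, the $\Z_p\bbr{\Gal(\wtk/k)}$-module $X(\wtk)$ is pseudo-null.
\end{conjecture}

If $k$ has a single prime above $p$ and $p\nmid h(k)$, then $X(\wtk)=0$. Minardi \cite{Minardi1986} proved GGC for imaginary quadratic fields whenever $p\nmid h(k)$, so each of these fields satisfies it at all but finitely many primes. Itoh \cite{Itoh2011} extended his method to imaginary abelian quartic fields, and Fujii extended it to all CM-fields.

\begin{thm}[{\cite[Theorem~2]{Fujii2017}; see also \cite[Remark~3.4]{Fujii2022}}]\label{thm Fujii}
Let $p$ be an odd prime that is totally split in a CM-field $k$, and let $k^+_\infty$ be the cyclotomic $\Z_p$-extension of $k^+$. If $p\nmid h(k)$ and $X(k^+_\infty)=0$, then GGC holds for $(k,p)$.
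\end{thm}

Criteria of the same kind for other fields are due to Kataoka \cite{Kataoka2017} and Yanagisawa \cite[Theorem~1.16]{Yanagisawa2026a}, and a criterion in terms of $\Z_p^2$-extensions is due to Nguyen Quang Do \cite{Nguyen2025}. More recently, Yanagisawa \cite{Yanagisawa2026b} related GGC to restricted ramification and to Ozaki's Non-freeness Conjecture, and obtained a numerical criterion for a class of quartic CM-fields. These results allow one to verify GGC for a given pair $(k,p)$. For a fixed field of large degree, they do not say for how many $p$ the verification succeeds.

\subsection{Units and Wieferich primes}
The obstacle comes from the units. If $p$ is odd, is totally split in $k$, and does not divide $h(k)$, then the condition $X(k^+_\infty)=0$ is equivalent to the injectivity of
\begin{equation}\label{eq Fermat map}
E(k^+)/E(k^+)^p\longrightarrow\prod_{\pe\in S_p(k^+)}(k^+_\pe)^\times/(k^+_\pe)^{\times p}
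\end{equation}
(see \cite[Theorem~1.10]{Yanagisawa2026a}). This says that a matrix of Fermat quotients has full rank modulo $p$, which is a higher rank form of the condition $2^{p-1}\not\equiv1\pmod{p^2}$. Even the latter condition was shown to hold for infinitely many primes only very recently \cite{NonWieferich1}, and then for more than a third of them \cite{NonWieferich2}. We do not know how to prove that \eqref{eq Fermat map} is injective for infinitely many $p$ when $k^+$ is a given field of large degree.

\subsection{Main results}
For $N\geq3$, let $\mu_N$ be the group of $N$-th roots of unity, let $\omega(N)$ be the number of odd primes dividing $N$, and put
\[
\eta(N)\coloneqq\frac{36\,(2+\log\varphi(N))}{\varphi(N)},
\]
where $\varphi$ is Euler's function. Our main theorem is unconditional, and its bound does not depend on $k$.

\begin{thm}\label{thm main}
Let $k$ be a CM-field containing $\Q(\mu_N)^+$. Then the set of primes $p$ that are ordinary for $k$ and for which GGC fails for $(k,p)$ has upper density at most $\eta(N)$.
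\end{thm}

\begin{cor}\label{cor main}
Let $k$ be a CM-field containing $\mu_N$. Then GGC holds for $(k,p)$ for a set of primes $p$ of lower density at least $1-2^{1-\omega(N)}-\eta(N)$. In particular, we have the following.
\begin{enumerate}[label=(\roman*)]
\item Let $\delta>0$. For all $N$ outside a set of integers of density zero, GGC holds for $\Q(\mu_N)$ at a set of primes of lower density greater than $1-\delta$.
\item Let $N_0=3\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19\cdot23$. For every totally real field or CM-field $F$, GGC holds for $F(\mu_{N_0})$ at a set of primes of lower density greater than $0.99$.
\end{enumerate}
\end{cor}

The modules in question need not be finite. For instance, $X(\wtk)$ is infinite for $k=\Q(\mu_{N_0})$ and every odd $p\nmid N_0$ (Remark~\ref{rem infinite}).

Theorem~\ref{thm main} is a combination of two results. The first shows that the map \eqref{eq Fermat map} does not have to be injective: at unramified primes it only has to be non-zero. It also replaces total splitting by ordinarity.

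\begin{thm}\label{thm criterion}
Let $k$ be a CM-field of degree at least $8$, and let $p$ be an odd prime that is ordinary for $k$ and does not divide $h(k)$. Suppose that there are $\pe\in S_p(k^+)$ and $\ve_0\in E(k^+)$ such that $\ve_0$ is not the product of a root of unity and a $p$-th power in $k^+_\pe$. Then GGC holds for $(k,p)$.
\end{thm}

Neither Leopoldt's Conjecture nor Greenberg's Conjecture for $k^+$ is assumed here. The second result shows that this weaker condition holds for most primes. Let $W_N$ be the set of primes $p\nmid2N$ such that every unit of $\Q(\mu_N)^+$ is a $p$-th power in every $p$-adic completion of $\Q(\mu_N)^+$.

\begin{thm}\label{thm Wieferich}
The upper density of $W_N$ is at most $\eta(N)$.
\end{thm}

We outline the proofs. As in \cite{Minardi1986, Itoh2011, Fujii2017}, we prove pseudo-nullity by induction along a tower of multiple $\Z_p$-extensions. Fujii's tower begins with the $\Z_p$-extension ramified at a $p$-adic CM-type, and controlling it takes all the units. Our tower begins with the anticyclotomic extension ramified only at the two primes above $\pe$, which a single unit controls. The price is that each step of the induction produces divisors passing through characters of finite order. At these characters we compute the linear terms of a presentation by the reciprocity law, and we exclude the divisors by the strong six exponentials theorem. For related uses of transcendence theory at trivial zeros, see \cite{BD2021, Maksoud}.

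For Theorem~\ref{thm Wieferich}, we construct a non-zero determinant from the Taylor expansions of $\log t$ and $\log(1-t)$ at the primitive $N$-th roots of unity. For $p\in W_N$, these expansions satisfy an extra linear relation modulo $p$, given by the finite logarithm of \cite{EG2002}, so a high power of $p$ divides the determinant. The idea of bounding Wieferich primes by the divisibility of a determinant appears in the recent work on the base $2$ cited above, although we use none of its results. Weighing congruences at many primes against an archimedean estimate goes back to the algebraicity criteria of D.~V.~and G.~V.~Chudnovsky (see \cite{Bost2001}).

\begin{rem}\label{rem limits}
We do not obtain density $1$ for any fixed field. The exceptional set in Theorem~\ref{thm main} has at most the density of $36(2+\log\varphi(N))$ residue classes modulo $N$. The theorem therefore says nothing about a single class, such as that of the primes totally split in $\Q(\mu_N)$, although Theorem~\ref{thm criterion} can be applied to those primes one at a time. It does reach residue degree $2$. If $N$ is the product of the first $\omega$ odd primes, then $2^\omega-2$ classes consist of ordinary primes of residue degree $2$, whereas $\log\varphi(N)=O(\omega\log\omega)$. So GGC holds for $\Q(\mu_N)$ at a proportion $1-o(1)$ of these primes as $\omega\to\infty$.
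\end{rem}

\subsection*{Structure of the present article}
Section~\ref{section preliminaries} contains the commutative algebra and the transcendence theorems that we need. In \S\ref{section CM} we describe anticyclotomic extensions and their units. Theorem~\ref{thm criterion} is proved in \S\ref{section criterion}. Theorem~\ref{thm Wieferich} is proved in \S\ref{section Wieferich}, which can be read on its own. In \S\ref{section main} we deduce Theorem~\ref{thm main} and Corollary~\ref{cor main} and give an example.

\section{Preliminaries}\label{section preliminaries}
\subsection{Modules over completed group algebras}
Let $\Gamma\simeq\Z_p^r$ with $r\geq1$, and put $\Lambda\coloneqq\Z_p\bbr{\Gamma}$. A finitely generated $\Lambda$-module is pseudo-null if and only if its support contains no prime of height one. We often use the following fact: if $M$ is finitely generated and $\Lambda\to R$ is a homomorphism of commutative rings, then $\Supp(R\otimes_\Lambda M)$ is the inverse image of $\Supp M$. For a pro-$p$-group $G$, the augmentation ideal of $\Z_p\bbr{G}$ is written $I_p(G)$.

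Let $\chi\colon\Gamma\to\C_p^\times$ be a character of finite order, extended to a ring homomorphism on $\Lambda$. Choose a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma$. Let $R\coloneqq\C_p\bbr{T_1,\dots,T_r}$, with maximal ideal $\fn$, and define $\Lambda\to R$ by $\gamma_i\mapsto\chi(\gamma_i)(1+T_i)$. Put $V\coloneqq\C_p\otimes_{\Z_p}\Gamma$. We regard $\Gamma$ as a subgroup of $V$, and use additive notation when we do so. We identify $\fn/\fn^2$ with $V$ by $T_i\leftrightarrow\gamma_i$. If $\gamma\in\Gamma$ and $\chi(\gamma)=1$, then $\gamma-1$ maps into $\fn$, and its class in $\fn/\fn^2$ is $\gamma\in V$.

For a finitely generated $\Lambda$-module $M$, put $M_R\coloneqq R\otimes_\Lambda M$ and
\[
\gr_\chi M\coloneqq\bigoplus_{i\geq0}\fn^iM_R/\fn^{i+1}M_R.
\]
This is a module over the polynomial ring $\Sym V$, generated by its part of degree $0$.

\begin{lem}\label{lem graded}
Suppose that $\gr_\chi M$ has Krull dimension at most $r-2$. If $(f)$ is a prime of height one in $\Supp M$, then $\chi(f)\neq0$.
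\end{lem}
\begin{proof}
If $\chi(f)=0$, then $f$ maps into $\fn$. Every prime of $R$ containing $f$ belongs to $\Supp M_R$, so $\dim M_R\geq r-1$. But $M_R$ and $\gr_\chi M$ have the same dimension \cite[Theorem~4.5.6]{BH1998}.
\end{proof}

A finitely generated $\Sym V$-module has dimension at most $r-2$ if it is annihilated by a set of polynomials without a common irreducible factor. Our annihilators will be determinants: a module generated by $x,x'$ with $ax+a'x'=cx+c'x'=0$ is annihilated by $ac'-a'c$.

\subsection{Logarithms of algebraic units}
We regard $\Qbar$ as a subfield of $\C_p$. Let $\overline{\Z}^\times$ be the group of algebraic units and put $\mathcal{U}\coloneqq\Qbar\otimes_\Z\overline{\Z}^\times$. The $p$-adic logarithm extends to a $\Qbar$-linear map $\log_p\colon\mathcal{U}\to\C_p$.

\begin{thm}\label{thm transcendence}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textup{(Baker--Brumer \cite{Brumer1967})} The map $\log_p\colon\mathcal{U}\to\C_p$ is injective.
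\item \textup{(Roy \cite[Corollary~2]{Roy1992})} Consider a $3\times2$ matrix with entries in $\log_p(\mathcal{U})$. If its rows are linearly independent over $\Qbar$, and so are its columns, then it has rank $2$.
\end{enumerate}
\end{thm}
Both statements are recalled in this $p$-adic form in \cite[Proposition~2.1.2 and Corollary~2.2.2]{Maksoud}.

\section{Lemmas on CM-fields}\label{section CM}
In this section and the next, $k$ is a CM-field of degree $2d$ with $d\geq4$, and $p$ is an odd prime that is ordinary for $k$ and does not divide $h(k)$. Put $S\coloneqq S_p(k^+)$. For elements $\pe,\qu,\er$ of $S$, we choose primes $\Pe,\Qu,\Er$ of $k$ above them. Thus $k_\Qu=k^+_\qu$.

\subsection{Anticyclotomic extensions}
Let $A$ be a non-empty subset of $S$. Let $G_A$ be the Galois group of the maximal pro-$p$-extension of $k$ unramified outside the primes above $A$. Complex conjugation acts on the abelianization of $G_A$. Let $\Gamma_A$ be the largest torsion-free quotient of this abelianization on which it acts by inversion, and let $k^\an_A/k$ be the corresponding extension. Every intermediate field of $k^\an_A/k$ is Galois over $k^+$. Put $\Lambda_A\coloneqq\Z_p\bbr{\Gamma_A}$.

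For a finite subextension $K/k$ of $k^\an_A/k$ and a prime $v$ of $K$, let
\[
\rho_v\colon K_v^\times\longrightarrow\Gal(k^\an_A/K)\subseteq\Gamma_A
\]
be the local reciprocity map. For $g\in\Gal(K/k^+)$ and $u\in K^\times$, functoriality gives
\begin{equation}\label{eq conjugation}
\rho_{gv}(gu)=\pm\rho_v(u),
\end{equation}
with the sign $+$ if $g$ fixes $k$ and the sign $-$ otherwise. In particular, $\Qu$ and $\overline{\Qu}$ have the same inertia group $I_\qu$ and the same decomposition group $D_\qu$ in $\Gamma_A$.

\begin{lem}\label{lem structure}
We have $\Gamma_A=\prod_{\qu\in A}I_\qu$. For $\qu\in A$, the map $\rho_\Qu$ identifies $I_\qu$ with the unit group of $k_\Qu$ modulo roots of unity.
\end{lem}
\begin{proof}
Let $U_w$ be the group of principal units of $k_w$. Since $p\nmid h(k)$, class field theory identifies the abelianization of $G_A$ with the cokernel of $\Z_p\otimes E(k)\to\prod_{\qu\in A}(U_\Qu\times U_{\overline{\Qu}})$. The minus part of the source is finite, and $\prod_{\qu\in A}U_\Qu$ maps isomorphically onto the minus quotient of the target. Now divide by the torsion subgroup.
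\end{proof}

Hence $I_\qu$ does not depend on the set $A\ni\qu$, and for $A\subseteq B$ the map $\Gamma_B\to\Gamma_A$ is the projection. Put $V_\qu\coloneqq\C_p\otimes_{\Z_p}I_\qu$. Every continuous embedding $\sigma\colon k_\Qu\to\C_p$ defines a linear form $\ell_\sigma$ on $V_\qu$ such that $\ell_\sigma(\rho_\Qu(u))=\log_p\sigma(u)$ for all local units $u$.

\begin{lem}\label{lem Frobenius}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\qu\in S\setminus A$, then the Frobenius element $\Fr_\Qu\in\Gamma_A$ is non-trivial.
\item If $\qu\in A$ and $\rank_{\Z_p}\Gamma_A\geq2$, then $\rank_{\Z_p}D_\qu\geq2$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we may assume that $A=\{\er\}$. Let $\pi$ generate $\Qu^{h(k)}$. The reciprocity law and \eqref{eq conjugation} give
\[
h(k)\Fr_\Qu=-\rho_\Er(\pi)-\rho_{\overline{\Er}}(\pi)=\rho_\Er(\overline{\pi}/\pi).
\]
This is non-zero by Lemma~\ref{lem structure}, as $\overline{\pi}/\pi$ is not a root of unity. In (ii), either $A=\{\qu\}$ and $D_\qu=\Gamma_A$, or $D_\qu/I_\qu$ is infinite by (i) applied to $A\setminus\{\qu\}$.
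\end{proof}

\subsection{Two lemmas on units}
\begin{lem}\label{lem real units}
Let $\sigma_1,\sigma_2\colon k^+\to\C_p$ be distinct embeddings. Then the vectors $(\log_p\sigma_1\ve,\log_p\sigma_2\ve)$, for $\ve\in E(k^+)$, span $\C_p^2$.
\end{lem}
\begin{proof}
Fix an embedding $\iota\colon\Qbar\to\C$. Since $d\geq4$, Dirichlet's theorem provides multiplicatively independent units $\ve_1,\ve_2,\ve_3$ such that the $3\times2$ matrix $(\log|\iota\sigma_j\ve_i|)$ has rank $2$. The rows of $(\log_p\sigma_j\ve_i)$ are independent over $\Qbar$ by Theorem~\ref{thm transcendence}(i). By the same theorem, a relation between the columns with coefficients $\beta_1,\beta_2\in\Qbar$ gives $\beta_1\otimes\sigma_1\ve_i+\beta_2\otimes\sigma_2\ve_i=0$ in $\mathcal{U}$ for all $i$. Applying $\beta\otimes u\mapsto\iota(\beta)\log|\iota u|$, we find $\beta_1=\beta_2=0$. So Theorem~\ref{thm transcendence}(ii) applies.
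\end{proof}

\begin{lem}\label{lem chi units}
Let $\chi$ be a non-trivial character of $\Gamma_A$ of finite order, and let $K$ be the fixed field of its kernel. Let $j\in\Gal(K/k^+)\setminus\Gal(K/k)$, and let $\sigma\colon K\to\C_p$ be an embedding. Then the vectors $(\log_p\sigma u,\log_p\sigma ju)$, for $u$ in the $\chi$-eigenspace of $\Qbar\otimes E(K)$, span $\C_p^2$.
\end{lem}
Here $\sigma$ and $j$ act on the second factor of the tensor product.
\begin{proof}
All infinite places split in $K/k$, so $(\Qbar\otimes E(K))\oplus\Qbar\simeq\Qbar[\Gal(K/k)]^d$. Hence the $\chi$-eigenspace has dimension $d$. Choose independent elements $u_1,u_2,u_3$ in it. The elements $ju_i$ lie in the $\chi^{-1}$-eigenspace, and $\chi^{-1}\neq\chi$ because $p$ is odd. Thus the six elements $u_i,ju_i$ are independent. By Theorem~\ref{thm transcendence}(i), the six numbers $\log_p\sigma u_i,\log_p\sigma ju_i$ are independent over $\Qbar$, and Theorem~\ref{thm transcendence}(ii) applies.
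\end{proof}

\section{Proof of Theorem~\ref{thm criterion}}\label{section criterion}
We keep the setting of \S\ref{section CM}, and fix $\pe$ and $\ve_0$ as in Theorem~\ref{thm criterion}.

\subsection{Modules of cocycles}
Let $A\subseteq S$ contain $\pe$. We write $w\mid A$ when $w$ lies above a member of $A$. For each $w\in S_p(k)$, fix a prime of $\Qbar$ above $w$, and let $G_w\subseteq G_A$ be its decomposition group. Put $b(g)\coloneqq1\otimes(g-1)\in\Lambda_A\cotimes_{\Z_p\bbr{G_A}}I_p(G_A)$ for $g\in G_A$, so that $b(gg')=b(g)+gb(g')$. We define $Y_A$ to be the quotient of
\[
\bigl(\Lambda_A\cotimes_{\Z_p\bbr{G_A}}I_p(G_A)\bigr)\oplus\bigoplus_{w\mid A}\Lambda_Ax_w,
\]
where the $x_w$ are free generators, by the relations
\begin{equation}\label{eq relations}
x_\Pe=0,\qquad b(g)=(g-1)x_w\quad(w\mid A,\ g\in G_w).
\end{equation}
Since $G_A$ is topologically finitely generated, $Y_A$ is a finitely generated $\Lambda_A$-module. A homomorphism from $Y_A$ to a finitely generated $\Lambda_A$-module $M$ is the same as a continuous cocycle $b\colon G_A\to M$ together with elements $x_w\in M$ satisfying \eqref{eq relations}.

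\begin{lem}\label{lem comparison}
If $Y_S$ is pseudo-null over $\Lambda_S$, then GGC holds for $(k,p)$.
\end{lem}
\begin{proof}
Put $\Gamma\coloneqq\Gal(\wtk/k)$ and $\Lambda\coloneqq\Z_p\bbr{\Gamma}$. Define $\widetilde{Y}$ in the same way as $Y_S$, with $\Lambda$ in place of $\Lambda_S$. Then $\Lambda_S\otimes_\Lambda\widetilde{Y}=Y_S$. If a prime $(f)$ of height one belonged to $\Supp\widetilde{Y}$, then any prime of height one of $\Lambda_S$ containing the image of $f$ would belong to $\Supp Y_S$. Such a prime exists, because the image of $f$ is not a unit. So $\widetilde{Y}$ is pseudo-null.

It remains to show that every prime $\fa\in\Supp X(\wtk)$ of height one belongs to $\Supp\widetilde{Y}$. Let $\kappa$ be the residue field at $\fa$, and put $\mathcal{M}\coloneqq\Gal(L(\wtk)/k)$, which is a quotient of $G_S$. The $X(\wtk)$-homology of the augmentation sequence of $\mathcal{M}$ gives an exact sequence
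\[
0\longrightarrow X(\wtk)\longrightarrow\Lambda\cotimes_{\Z_p\bbr{\mathcal{M}}}I_p(\mathcal{M})\longrightarrow I_p(\Gamma)\longrightarrow0,
\]
in which the first map is $g\mapsto1\otimes(g-1)$. The ideal $I_p(\Gamma)$ has height at least $2$, so $I_p(\Gamma)_\fa=\Lambda_\fa$ and the sequence splits after localization at $\fa$. Hence there is a $\Lambda$-homomorphism from the middle term to $\kappa$ that is non-zero on $X(\wtk)$. It gives a continuous cocycle $c$ on $\mathcal{M}$, with values in a finitely generated submodule of $\kappa$, that is non-zero on $X(\wtk)$.

Let $w\in S_p(k)$. The image $\mathcal{M}_w$ of $G_w$ in $\mathcal{M}$ is abelian, because the corresponding extension of $k_w$ lies in the composite of an abelian extension and an unramified extension. The image of $\mathcal{M}_w$ in $\Gamma$ has rank at least $2$ by Lemma~\ref{lem Frobenius}(ii). As $\fa$ has height one, there is $g_w\in\mathcal{M}_w$ with $g_w-1\neq0$ in $\kappa$. For $g\in\mathcal{M}_w$, commutativity gives $(g_w-1)c(g)=(g-1)c(g_w)$. Thus $c(g)=(g-1)y_w$, where $y_w\coloneqq c(g_w)/(g_w-1)$.

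The cocycle $g\mapsto c(g)-(g-1)y_\Pe$ and the elements $y_w-y_\Pe$ satisfy \eqref{eq relations}, and this cocycle is still non-zero on $X(\wtk)$. We obtain a non-zero homomorphism $\widetilde{Y}\to\kappa$, so $\fa\in\Supp\widetilde{Y}$.
\end{proof}

\begin{lem}\label{lem descent}
Let $\qu\in S\setminus A$ and $B\coloneqq A\cup\{\qu\}$. There is a homomorphism $Y_A\to\Lambda_A\otimes_{\Lambda_B}Y_B$ whose cokernel is annihilated by $\Fr_\Qu-1\in\Lambda_A$.
\end{lem}
\begin{proof}
Put $M\coloneqq\Lambda_A\otimes_{\Lambda_B}Y_B$. The cocycle $b$ defines a homomorphism $G_B\to M\rtimes\Gamma_A$. By \eqref{eq relations}, it is trivial on the inertia subgroups of $G_\Qu$ and $G_{\overline{\Qu}}$, so it factors through $G_A$. Together with the elements $x_w$ for $w\mid A$, it defines $Y_A\to M$. The cokernel is generated by $x_\Qu$ and $x_{\overline{\Qu}}$, and $b$ vanishes in it. The assertion follows from \eqref{eq relations}, since $\Fr_{\overline{\Qu}}$ is the inverse of $\Fr_\Qu$.
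\end{proof}

The next lemma is the source of all the relations that we use. Let $K/k$ be a finite subextension of $k^\an_A/k$, let $H\subseteq G_A$ be the subgroup fixing $K$, and let $J$ be the kernel of $\Lambda_A\to\Z_p[\Gal(K/k)]$. Let $E_A(K)$ be the group of elements of $K^\times$ that are units outside the primes above $A$. For a prime $w\mid A$ of $k$, let $w_K$ be the prime of $K$ below the fixed prime of $\Qbar$. Write each prime $v\mid A$ of $K$ as $v=g_vw_K$ with $g_v\in G_A$, and put
\[
x_v\coloneqq g_vx_w-b(g_v)\in Y_A.
\]
We take $g_v=1$ if $v=w_K$. For $g\in G_w$, the cocycle identity gives $b(g_vgg_v^{-1})=(g-1)x_v$. Therefore
\begin{equation}\label{eq local}
b(g)=(g-1)x_v\qquad(g\in g_vG_wg_v^{-1}).
\end{equation}

\begin{lem}\label{lem reciprocity}
We have $h(K)b(H)\subseteq JY_A$. Moreover, for every $u\in E_A(K)$,
\[
h(K)\sum_{v\mid A}(\rho_v(u)-1)x_v\in J^2Y_A.
\]
\end{lem}
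\begin{proof}
The restriction of $b$ to $H$, taken modulo $JY_A$, is a continuous homomorphism. By \eqref{eq local} it is trivial on the decomposition groups of the primes $v\mid A$, and it is unramified elsewhere. So it factors through the class group of $K$, which proves the first assertion.

For $g,g'\in H$ we now have $h(K)(b(gg')-b(g)-b(g'))=(g-1)h(K)b(g')\in J^2Y_A$. Thus $h(K)b$ induces a continuous homomorphism $H\to Y_A/J^2Y_A$. By \eqref{eq local}, it maps the local norm residue symbol of $u$ at $v\mid A$ to $h(K)(\rho_v(u)-1)x_v$. The symbols at all other places are trivial. The second assertion is therefore Artin's reciprocity law.
\end{proof}

For $K=k$, the factor $h(k)$ is a $p$-adic unit. In particular, Nakayama's lemma shows that the $x_w$ generate $Y_A$.

\subsection{The first step of the tower}
This is the only place where the hypothesis on $\ve_0$ is used.

\begin{lem}\label{lem base}
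Let $A=\{\pe\}$. If $\Gamma_A$ has rank $1$, then $Y_A$ is annihilated by $I_p(\Gamma_A)$. If $\Gamma_A$ has rank at least $2$, then $Y_A$ is pseudo-null.
\end{lem}
\begin{proof}
Put $I\coloneqq I_p(\Gamma_A)$ and identify $I/I^2$ with $\Gamma_A$. The module $Y_A$ is generated by $x_{\overline{\Pe}}$. For $\ve\in E(k^+)$, Lemma~\ref{lem reciprocity} with $K=k$ gives an annihilator $f_\ve\in I$ of $Y_A$ whose class in $I/I^2$ is $\rho_{\overline{\Pe}}(\ve)=-\rho_\Pe(\ve)$.

By Lemma~\ref{lem structure} and the hypothesis, $\rho_\Pe(\ve_0)$ is not divisible by $p$ in $\Gamma_A$. If the rank is $1$, then $f_{\ve_0}$ generates $I$. In general, $f_{\ve_0}$ is not in the square of the maximal ideal of the regular local ring $\Lambda_A$, so it is a prime element.

Suppose that the rank is at least $2$. Then $k^+_\pe$ has two distinct continuous embeddings into $\C_p$. By Lemma~\ref{lem real units}, there is a unit $\ve$ with $\rho_\Pe(\ve)\notin\Z_p\rho_\Pe(\ve_0)$. Reducing modulo $I^2$, we see that $f_{\ve_0}$ does not divide $f_\ve$. Hence $Y_A$ has two relatively prime annihilators.
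\end{proof}

\subsection{Characters of finite order}
In this subsection, $\qu\in S\setminus A$ and $B\coloneqq A\cup\{\qu\}$. Put $r\coloneqq\rank_{\Z_p}\Gamma_B$ and $V\coloneqq\C_p\otimes_{\Z_p}\Gamma_B$. The reciprocity maps take values in $\Gamma_B\subseteq V$. We use the same symbol for an element of $Y_B$ and its image in the degree $0$ part of $\gr_\chi Y_B$. We write $(V_\qu)$ for the ideal of $\Sym V$ generated by $V_\qu$.

\begin{lem}\label{lem nontrivial}
Let $\chi$ be a character of $\Gamma_B$ of finite order that is trivial on $D_\qu$ and non-trivial on $D_\er$ for every $\er\in A$. Then $\dim\gr_\chi Y_B\leq r-2$.
\end{lem}
\begin{proof}
Let $K$ be the fixed field of $\Ker\chi$. We apply Lemma~\ref{lem reciprocity} to $B$ and $K$. Note that $J$ maps into $\fn$ and that $h(K)$ is invertible in $\C_p$.

We first work in degree $0$. There $b$ vanishes on $H$, so it is a cocycle on the abelian group $\Gal(K/k)$. Choose $g_0\in G_\Pe$ with $\chi(g_0)\neq1$. Since $x_\Pe=0$, we have $b(g_0)=0$. The identity $(\chi(g_0)-1)b(g)=(\chi(g)-1)b(g_0)$ then shows that $b=0$ in degree $0$. By \eqref{eq relations}, $x_w=0$ in degree $0$ for $w\mid A$. Hence $\gr_\chi Y_B$ is generated by $x_\Qu$ and $x_{\overline{\Qu}}$, and $x_v=\chi(g_v)x_w$ in degree $0$ for every prime $v$ of $K$ above $w\mid B$.

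The primes $\Qu$ and $\overline{\Qu}$ split completely in $K$. Put $v\coloneqq\Qu_K$ and $v'\coloneqq\overline{\Qu}_K$. By Lemma~\ref{lem reciprocity} and \eqref{eq conjugation}, every $u\in E_B(K)$ gives the relation
\[
\sum_{g\in\Gal(K/k)}\chi(g)\bigl(\rho_v(g^{-1}u)\,x_\Qu+\rho_{v'}(g^{-1}u)\,x_{\overline{\Qu}}\bigr)=0
\]
in degree $1$. It extends linearly to $\Qbar\otimes E_B(K)$. For $u$ in the $\chi$-eigenspace, it becomes
\[
\rho_v(u)\,x_\Qu+\rho_{v'}(u)\,x_{\overline{\Qu}}=0.
\]
So for any $u,u'$ in this eigenspace, $\gr_\chi Y_B$ is annihilated by
\[
\Delta(u,u')\coloneqq\rho_v(u)\rho_{v'}(u')-\rho_v(u')\rho_{v'}(u)\in\Sym^2V.
\]

If $u,u'$ lie in $\Qbar\otimes E(K)$, then $\Delta(u,u')\in\Sym^2V_\qu$. Choose $j\in\Gal(K/k^+)$ with $jv'=v$. It does not fix $k$, so $\rho_{v'}(u)=-\rho_v(ju)$ by \eqref{eq conjugation}. Choose also a continuous embedding $\sigma$ of $K_v=k_\Qu$ into $\C_p$. The form $\ell_\sigma$ sends the pair $(\rho_v(u),\rho_{v'}(u))$ to $(\log_p\sigma u,-\log_p\sigma ju)$. By Lemma~\ref{lem chi units}, we obtain a non-zero annihilator $\Delta_1\in\Sym^2V_\qu$.

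Modulo $V_\qu$ we have $\rho_v(u)=\ord_v(u)\Fr_\Qu$ and $\rho_{v'}(u)=-\ord_{v'}(u)\Fr_\Qu$, where $\Fr_\Qu\in\Gamma_A$. Take generators of powers of $v$ and $v'$, project them to the $\chi$-eigenspace, and rescale. Since $v$ and $v'$ have trivial stabilizers in $\Gal(K/k)$, this produces $u$ and $u'$ on which $(\ord_v,\ord_{v'})$ takes the values $(1,0)$ and $(0,1)$. The annihilator $\Delta_2\coloneqq\Delta(u,u')$ is congruent to $-\Fr_\Qu\cdot\Fr_\Qu$ modulo $(V_\qu)$. So $\Delta_2\notin(V_\qu)$ by Lemma~\ref{lem Frobenius}(i).

Every irreducible factor of $\Delta_1$ is a homogeneous element of $\Sym V_\qu$ of positive degree, and hence lies in $(V_\qu)$. Thus $\Delta_1$ and $\Delta_2$ are relatively prime.
\end{proof}

\begin{lem}\label{lem trivial}
Suppose that $A=\{\pe\}$ and that $I_\pe$ has rank $1$. Then $\dim\gr_\chi Y_B\leq r-2$ for the trivial character $\chi$.
\end{lem}
\begin{proof}
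Since $x_\Pe=0$, the module $\gr_\chi Y_B$ is generated by
\[
y_\pe\coloneqq x_\Pe-x_{\overline{\Pe}},\qquad y_\qu\coloneqq x_\Qu-x_{\overline{\Qu}},\qquad z\coloneqq x_\Pe+x_{\overline{\Pe}}-x_\Qu-x_{\overline{\Qu}}.
\]
Lemma~\ref{lem reciprocity} with $K=k$ gives $\sum_{w\mid B}\rho_w(u)x_w=0$ for $u\in E_B(k)$. We bound the dimensions of the submodule generated by $z$ and of the submodule generated by $y_\pe,y_\qu$.

If $u\overline{u}=1$, then $\rho_{\overline{w}}(u)=\rho_w(u)$ by \eqref{eq conjugation}, and so $\rho_\Pe(u)=-\rho_\Qu(u)$ by the reciprocity law. The relation becomes $\rho_\Pe(u)z=0$. Take $u=\pi/\overline{\pi}$. If $\pi$ generates a power of $\Qu$, then $\rho_\Pe(u)$ is a non-zero element of $V_\pe$ by Lemma~\ref{lem structure}. If $\pi$ generates a power of $\Pe$, then $\rho_\Pe(u)=-\rho_\Qu(u)$ is a non-zero element of $V_\qu$. So $z$ has two relatively prime annihilators.

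If $u\in k^+$, then $\rho_{\overline{w}}(u)=-\rho_w(u)$, and the relation becomes $\rho_\Pe(u)y_\pe+\rho_\Qu(u)y_\qu=0$. Hence $y_\pe$ and $y_\qu$ are annihilated by
\[
\Delta(u,u')\coloneqq\rho_\Pe(u)\rho_\Qu(u')-\rho_\Pe(u')\rho_\Qu(u)
\]
for all $u,u'\in E_B(k)\cap k^+$. By Lemma~\ref{lem real units}, applied to embeddings inducing $\pe$ and $\qu$, there are $\ve,\ve'\in E(k^+)$ with $\Delta(\ve,\ve')\neq0$. Since $V_\pe$ is a line, $\Delta(\ve,\ve')=\alpha\beta$ with non-zero $\alpha\in V_\pe$ and $\beta\in V_\qu$. The unit $\ve$ has infinite order, so $\rho_\Pe(\ve)\in V_\pe$ and $\rho_\Qu(\ve)\in V_\qu$ are non-zero. Let $\varpi_\pe,\varpi_\qu\in k^+$ generate powers of $\pe,\qu$. Lemma~\ref{lem Frobenius}(i) gives
\begin{align*}
\Delta(\ve,\varpi_\pe)&\equiv-\rho_\Pe(\varpi_\pe)\rho_\Qu(\ve)\not\equiv0\pmod{(V_\pe)},\\
\Delta(\ve,\varpi_\qu)&\equiv\rho_\Pe(\ve)\rho_\Qu(\varpi_\qu)\not\equiv0\pmod{(V_\qu)}.
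\end{align*}
Thus $\alpha$ does not divide $\Delta(\ve,\varpi_\pe)$ and $\beta$ does not divide $\Delta(\ve,\varpi_\qu)$. The three annihilators have no common irreducible factor.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem~\ref{thm criterion}]
We prove the following for every $A\subseteq S$ containing $\pe$, by induction on $\#A$.
\begin{equation}\label{eq claim}
\text{Every prime of height one in $\Supp Y_A$ is equal to $I_p(\Gamma_A)$.}
\end{equation}
If $\Gamma_A$ has rank at least $2$, this says that $Y_A$ is pseudo-null. So the case $A=S$ proves the theorem, by Lemma~\ref{lem comparison}. The case $A=\{\pe\}$ is Lemma~\ref{lem base}.

Assume \eqref{eq claim} for $A$, and let $B=A\cup\{\qu\}$ with $\qu\notin A$. Suppose that $\Supp Y_B$ contains a prime $(f)$ of height one. Choose a prime $\fa$ of height one of $\Lambda_A$ containing the image of $f$. Then $\fa\in\Supp(\Lambda_A\otimes_{\Lambda_B}Y_B)$. By Lemma~\ref{lem descent}, either $\Fr_\Qu-1\in\fa$ or $\fa\in\Supp Y_A$. In the second case $\fa=I_p(\Gamma_A)$, so $\Fr_\Qu-1\in\fa$ in both cases.

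By Lemma~\ref{lem Frobenius}(i), there is a basis $\gamma_1,\dots,\gamma_s$ of $\Gamma_A$ with $\Fr_\Qu=\gamma_1^{p^e}$ for some $e\geq0$. The prime factors of $\gamma_1^{p^e}-1$ are the cyclotomic polynomials $\Phi_{p^i}(\gamma_1)$ with $0\leq i\leq e$. So $\fa=(\Phi_{p^i}(\gamma_1))$ for one such $i$. Let $\chi$ be any character of $\Gamma_A$ of finite order such that $\chi(\gamma_1)$ has order exactly $p^i$, and regard it as a character of $\Gamma_B$. Then $\chi(f)=0$, and $\chi$ is trivial on $D_\qu$.

Suppose that $s=1$. Then $A=\{\pe\}$ and $I_\pe=\Gamma_A$. Lemma~\ref{lem nontrivial} applies if $\chi$ is non-trivial, and Lemma~\ref{lem trivial} applies if $\chi$ is trivial.

Suppose that $s\geq2$, and let $\Gamma'$ be the closed subgroup generated by $\gamma_2,\dots,\gamma_s$. By Lemma~\ref{lem Frobenius}(ii), for each $\er\in A$ there is a non-trivial element $\delta_\er\in D_\er\cap\Gamma'$. Choose a homomorphism $\Gamma'\to\Z_p$ that is non-zero on every $\delta_\er$, and compose it with a faithful character of $\Z/p^n\Z$ for a large $n$. Taking this as the restriction of $\chi$ to $\Gamma'$, we get $\chi(\delta_\er)\neq1$ for all $\er\in A$. So Lemma~\ref{lem nontrivial} applies.

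In every case we have found $\chi$ with $\chi(f)=0$ and $\dim\gr_\chi Y_B\leq\rank_{\Z_p}\Gamma_B-2$. This contradicts Lemma~\ref{lem graded}.
\end{proof}

\begin{rem}
The inequality $d\geq4$ was needed only in Lemma~\ref{lem real units}; elsewhere $d\geq3$ suffices. For $d=3$, that lemma is Leopoldt's Conjecture for $(k^+,p)$, so Theorem~\ref{thm criterion} holds for sextic CM-fields under that conjecture. For $d=2$ and $p$ totally split, the statement of Theorem~\ref{thm criterion} follows from Theorem~\ref{thm Fujii}.
\end{rem}

\section{Proof of Theorem~\ref{thm Wieferich}}\label{section Wieferich}
Write $\varphi\coloneqq\varphi(N)$. We may assume that $\varphi\geq4$, since otherwise $\eta(N)>1$. Let $\zeta$ be a primitive $N$-th root of unity. We use two variables, related by $t=\zeta+(1-\zeta)y$, and the following elements of $\Q(\zeta)\bbr{y}$:
\[
f_0\coloneqq1,\qquad f_1\coloneqq\log\frac{t}{\zeta}=\log\bigl(1+(\zeta^{-1}-1)y\bigr),\qquad f_2\coloneqq\log\frac{1-t}{1-\zeta}=\log(1-y).
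\]
For $j\geq1$, the coefficients of $y^j$ in $f_1$ and $f_2$ lie in $j^{-1}\Z[\zeta]$.

\subsection{A relation modulo $p$}
\begin{lem}\label{lem congruence}
Let $p\in W_N$. There is a polynomial $\lambda_p\in\Z[t]$ of degree at most $p$ such that the coefficients of $1,y,\dots,y^{p-1}$ in
\[
R_p\coloneqq\lambda_p(t)-t^pf_1-(1-t)^pf_2
\]
lie in $p\Z_{(p)}[\zeta]$.
\end{lem}
\begin{proof}
Let $\sigma_p$ be the automorphism $\zeta\mapsto\zeta^p$. The Fermat quotient
\[
q(\alpha)\coloneqq\frac1p\Bigl(\frac{\alpha^p}{\sigma_p(\alpha)}-1\Bigr)\bmod p
\]
is a Galois equivariant homomorphism $(\Z_p\otimes\Z[\zeta])^\times\to\Z[\zeta]/p$. It vanishes on $p$-th powers, and hence on the real units, as $p\in W_N$. The $2N$-th power of any unit of $\Z[\zeta]$ is real and $p\nmid2N$, so $q$ vanishes on $\Z[\zeta]^\times$.

The conjugates of $1-\zeta$ differ from one another by units. Hence $q(1-\zeta)$ is Galois invariant, and so it lies in $\F_p$, because $p$ is unramified. This means that $(1-\zeta)^p\equiv(1+pc)(1-\zeta^p)\pmod{p^2}$ for some $c\in\Z$. Put
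\[
\lambda_p(t)\coloneqq\frac{(1-t)^p-(1+pc)(1-t^p)}{p}\in\Z[t].
\]
The constant term of $R_p$ is $\lambda_p(\zeta)$, which is divisible by $p$. Since $df_1/dt=1/t$ and $df_2/dt=-1/(1-t)$, we have
\[
\frac{dR_p}{dy}=p\,(1-\zeta)\bigl(ct^{p-1}-t^{p-1}f_1+(1-t)^{p-1}f_2\bigr).
\]
For $1\leq j\leq p-1$, the coefficient of $y^{j-1}$ on the right lies in $p\Z_{(p)}[\zeta]$. Dividing it by $j$ gives the coefficient of $y^j$ in $R_p$.
\end{proof}

\subsection{A zero estimate}
The next lemma is a Wronskian argument of the classical Siegel--Shidlovskii type.

\begin{lem}\label{lem zero}
Let $P_0,P_1,P_2\in\Q[t]$ have degree less than $n$ and not all be zero. If $F\coloneqq P_0+P_1f_1+P_2f_2$ is divisible by $y^m$, then $\varphi\cdot(m-2)\leq3n$.
\end{lem}
\begin{proof}
Fix an embedding $\Q(\zeta)\subseteq\C$. Put $\partial\coloneqq t(1-t)\,d/dt$, so that $\partial f_1=1-t$ and $\partial f_2=-t$. Let $Q_1,\dots,Q_s$, with $0\leq s\leq2$, be a basis of the $\Q$-span of $P_1$ and $P_2$. Then $F=P_0+\sum_lQ_lg_l$, where the $g_l$ are $\Q$-linear combinations of $f_1$ and $f_2$. By induction on $i$,
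\[
\partial^iF=C_i+\sum_l(\partial^iQ_l)g_l\qquad\text{with }C_i\in\Q[t],\quad\deg C_i\leq n-1+i.
\]
Let $W$ be the Wronskian of $F,Q_1,\dots,Q_s$ with respect to $\partial$. A column operation replaces $\partial^iF$ by $C_i$. So $W\in\Q[t]$ and $\deg W\leq\sum_{i=0}^s(n-1+i)\leq3n$.

The functions $1,f_1,f_2$ are linearly independent over $\C(t)$, as their monodromy around $0$ and $1$ shows. So $F$ is not a polynomial if $s\geq1$, and $F=P_0\neq0$ if $s=0$. In both cases $F,Q_1,\dots,Q_s$ are linearly independent over $\C$, and hence $W\neq0$.

Each $\partial^iF$ with $i\leq2$ vanishes to order at least $m-2$ at $t=\zeta$, and therefore so does $W$. As $W$ has rational coefficients, the same holds at all $\varphi$ conjugates of $\zeta$.
\end{proof}

\subsection{The determinant}
\begin{proof}[Proof of Theorem~\ref{thm Wieferich}]
Let $n$ be a large integer. Put $m\coloneqq\lfloor3n/\varphi\rfloor+3$, and let $e_m$ be the least common multiple of $1,\dots,m$. Identify $\Q^{3n}$ with the space of triples of polynomials of degree less than $n$. By Lemma~\ref{lem zero}, the $\Q$-linear map
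\[
\Psi\colon\Q^{3n}\longrightarrow\Q(\zeta)[y]/(y^m),\qquad(P_0,P_1,P_2)\longmapsto e_m(P_0f_0+P_1f_1+P_2f_2)
\]
is injective. Consider the matrix with columns indexed by $(i,a)$, for $0\leq i\leq2$ and $0\leq a<n$, and rows indexed by $(\tau,j)$, for $\tau\in\Gal(\Q(\zeta)/\Q)$ and $0\leq j<m$, whose entry is the image under $\tau$ of the coefficient of $y^j$ in $e_mt^af_i$. Its entries lie in $\Z[\zeta]$. It represents the extension of scalars of $\Psi$ to $\Q(\zeta)$, so it has rank $3n$. Choose a non-zero minor $D\in\Z[\zeta]$ of size $3n$.

We first bound $D$ from above. Fix any complex embedding of $\Q(\zeta)$. On the disc $|y|\leq1/\varphi\leq1/4$, the $f_i$ are holomorphic with $|f_i|\leq1$, and $|t^a|\leq(1+2/\varphi)^n\leq\exp(2n/\varphi)$. By Cauchy's inequality, every entry has absolute value at most $e_m\varphi^m\exp(2n/\varphi)$. As $n\to\infty$ we have $m\sim3n/\varphi$, and $\log e_m\sim m$ by the prime number theorem. Hence, in every complex embedding,
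\begin{equation}\label{eq upper}
\log|D|\leq3n\Bigl(\log(3n)+\log e_m+m\log\varphi+\frac{2n}{\varphi}\Bigr)=\frac{15+9\log\varphi}{\varphi}\,n^2+o(n^2).
\end{equation}

Now let $p\in W_N$ with $m\leq p<n$. The $n-p$ triples
\[
t^a\cdot\bigl(\lambda_p(t),\,-t^p,\,-(1-t)^p\bigr)\qquad(0\leq a<n-p)
\]
lie in $\Z^{3n}$. Their second components show that they are linearly independent modulo $p$, so they extend to a basis of $\Z_{(p)}^{3n}$. By Lemma~\ref{lem congruence} and the inequality $m\leq p$, our matrix sends each of them to a vector with entries in $p\Z_{(p)}[\zeta]$. Therefore $p^{n-p}$ divides $D$.

The quotient of $D$ by the product of these prime powers is a non-zero algebraic integer, so one of its conjugates has absolute value at least $1$. By \eqref{eq upper},
\[
\sum_{p\in W_N,\ m\leq p<n}(n-p)\log p\leq\frac{15+9\log\varphi}{\varphi}\,n^2+o(n^2).
\]
Take $n=2x$ for an integer $x$. Then $n-p\geq x$ for $p\leq x$, and $\sum_{p<m}\log p\sim6x/\varphi$. We obtain
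\[
\sum_{p\in W_N,\ p\leq x}\log p\leq\frac{66+36\log\varphi}{\varphi}\,x+o(x)\leq\eta(N)x+o(x).
\]
For any $0<\theta<1$, the number of primes $p\leq x$ in $W_N$ is therefore at most $x^\theta+(\eta(N)+o(1))x/(\theta\log x)$. Letting $\theta\to1$ proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm main} and an example}\label{section main}
\begin{proof}[Proof of Theorem~\ref{thm main}]
We may assume that $\eta(N)<1$. Then $[k:\Q]\geq\varphi(N)\geq8$. By Theorem~\ref{thm Wieferich}, it suffices to prove GGC for every ordinary prime $p\notin W_N$ that is unramified in $k$ and does not divide $2Nh(k)$.

There is a unit $\ve_0$ of $\Q(\mu_N)^+$ that is not a $p$-th power in the completion at some $p$-adic prime. Let $\pe$ be a prime of $k^+$ above that prime. In a finite unramified extension of $\Q_p$ with $p$ odd, a unit is a $p$-th power if and only if its logarithm is divisible by $p^2$, and every root of unity is a $p$-th power. Hence $\ve_0$ and $\pe$ satisfy the hypothesis of Theorem~\ref{thm criterion}.
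\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor main}]
We may assume that $\omega(N)\geq1$. Suppose that $p\nmid N$ is not ordinary for $k$. Then complex conjugation fixes a $p$-adic prime of $k$, and hence one of $\Q(\mu_N)$. So $p^e\equiv-1\pmod N$ for some $e\geq1$. For every odd prime $l\mid N$, the order of $p$ modulo $l$ then divides $2e$ but not $e$. Thus these $\omega(N)$ orders all have the same $2$-adic valuation. In a cyclic group of even order, at most half of the elements have an order with a prescribed $2$-adic valuation. By the Chinese remainder theorem and the equidistribution of primes in residue classes, the non-ordinary primes have upper density at most $2^{1-\omega(N)}$. The first assertion now follows from Theorem~\ref{thm main}.

Assertion (i) holds because $\eta(N)\to0$, and because the integers with at most a given number of prime divisors have density zero. For (ii), the field $F(\mu_{N_0})$ is a CM-field, $\omega(N_0)=8$, and $\varphi(N_0)=36495360$. So $2^{-7}+\eta(N_0)<0.008$.
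\end{proof}

\begin{rem}\label{rem infinite}
Let $k$ be an imaginary abelian field of degree $2d$, and let $p$ be an odd prime with $s\coloneqq\#S_p(k)\geq8$. Then $X(\wtk)$ is infinite, by a rank count in the spirit of \cite[Lemma~3.9]{Fujii2022}. Indeed, put $\Gamma\coloneqq\Gal(\wtk/k)$, and let $\mathfrak{X}$ be the Galois group of the maximal abelian pro-$p$-extension of $\wtk$ unramified outside $p$. Leopoldt's Conjecture holds for $k$ \cite{Brumer1967}, so the five-term homology sequence embeds $\bigwedge^2\Gamma$, of rank $\binom{d+1}{2}$, into the coinvariants $\mathfrak{X}_\Gamma$. Let $n\coloneqq2d/s$ be the local degree, and let $a$ be the rank of a decomposition group at $p$ in $\Gamma$, so that $1\leq a\leq n+1$. By the local five-term sequence, the inertia groups above a given prime of $k$ generate a subgroup of $\mathfrak{X}_\Gamma$ of rank at most $\binom a2+n+1-a\leq\binom{n+1}{2}$. Hence
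\[
\rank_{\Z_p}X(\wtk)_\Gamma\geq\binom{d+1}{2}-s\binom{n+1}{2}=\frac{d(d-2n-1)}{2}>0.
\]
The group $(\Z/N_0\Z)^\times$ has exponent $7920$, so $s\geq4608$ for $k=\Q(\mu_{N_0})$ and every $p\nmid N_0$.
\end{rem}

We end with a totally split prime to which Theorem~\ref{thm criterion} applies and Theorem~\ref{thm Fujii} does not.

\begin{example}
Let $k=\Q(\sqrt2,\sqrt5,\sqrt{-3})$ and $p=31$, which is totally split in $k$. The seven quadratic subfields have class numbers $1$, $2$ or $4$, so $31\nmid h(k)$.

Put $u\coloneqq(1+\sqrt2)^{15}=275807+195025\sqrt2$. Since $275807=7\cdot31^2\cdot41$, we have $u^2=1+2\cdot275807\,u\equiv1\pmod{31^2}$. So $1+\sqrt2$ gives a non-trivial element of the kernel of \eqref{eq Fermat map}, and $X(k^+_\infty)\neq0$.

On the other hand, $\ve_0\coloneqq(1+\sqrt5)/2$ satisfies $\ve_0^{30}=514229+832040\,\ve_0$, and $31^2\nmid832040$. Hence $\ve_0$ is not a $31$st power in some $31$-adic completion of $k^+$, and GGC holds for $(k,31)$ by Theorem~\ref{thm criterion}. By \cite[Proposition~2.1]{Fujii2011} and \cite[Proposition~5.1]{Yanagisawa2026b}, Ozaki's Non-freeness Conjecture and the non-coincidence conjecture of \cite{Yanagisawa2026b} hold for $(k,31)$ as well.
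\end{example}

\subsection*{Use of AI}
This article was written by an AI system. No computer calculation is used in it.

\end{document}
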